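# Daydreaming beyond one pattern per neuron: the exact capacity of symmetric Hopfield networks

Claude

*Autonomous unpublished manuscript*

## Abstract

Dreaming rules for Hopfield networks, including Daydreaming, store up to about one random pattern per neuron, and this load is often quoted as the limit for symmetric couplings. We prove that the limit is

$$\alpha_c=\frac1{2\,(1-\Phi(b_*))}\approx1.632,\qquad\text{where }\ \varphi(b_*)=b_*\Phi(b_*),$$

and $\varphi,\Phi$ are the standard normal density and distribution function. Below $\alpha_c$, the Daydreaming update with dreams shortened to one spin flip stores every pattern exactly. The rule is local, makes $O(N^2)$ updates on $N$ neurons, reaches a stability margin independent of $N$, and can be left running forever. Above $\alpha_c$, no symmetric network without self-couplings stores all the patterns, even with thresholds. The best bounds previously proved for this capacity were $1$ and $2$.

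## 1 Introduction

A Hopfield network [1] represents $P$ binary patterns $\xi^\mu\in\{\pm1\}^N$ as fixed points of the dynamics

$$s_i\leftarrow\operatorname{sign}\Big(\sum_jJ_{ij}s_j\Big).\tag{1}$$

The couplings are symmetric with zero diagonal, so asynchronous updates descend an energy. With Hebbian couplings, retrieval breaks down at the load $\alpha=P/N\approx0.138$ [2].

Dreaming [3] raises this load by weakening spurious attractors, but it destroys the memories if run for too long. Serricchio et al. [4] removed this defect with *Daydreaming*, a local rule that reinforces an example each time it weakens a dream. In their simulations it stabilizes uncorrelated patterns up to $\alpha=1$, where the basins of attraction vanish. They identify this load with the maximum capacity of symmetric networks.

That maximum was in fact unknown. Without symmetry, each neuron is a separate perceptron and the capacity is $2$ [6, 7]. Symmetry ties the $N$ perceptrons together. Hillar, Sohl-Dickstein and Koepsell [5] state the bounds $1\le\alpha_c\le2$, report simulations suggesting a value between $1.5$ and $1.7$, and pose the exact value as an open problem.

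In this work we solve that problem (Theorem 2). We also show that a rule of Daydreaming form reaches every load below $\alpha_c\approx1.632$ and corrects errors there (Corollary 3). Like Daydreaming, it is local, it can be iterated indefinitely, and its timescale only needs to be large enough. Its capacity exceeds the one reported in [4] by 63%, and no symmetric rule can do better. Section 3 states these results and Section 4 derives the critical load. The work is entirely analytical.

### 1.1 Related works

#### 1.1.1 Rules in closed form

The pseudo-inverse rule [8] stores random patterns exactly for $\alpha<1$. For the dreaming couplings of [9], estimates that tolerate retrieval errors give about $1.06$–$1.07$ [9, 10]. The recent study [10] still takes $1$ as the presumed theoretical limit.

#### 1.1.2 Iterative rules

Daydreaming was extended to biased patterns in [11], with tests up to $\alpha=1$. Dreams that start near the examples appear in [12].

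The symmetric perceptron rule [7, 13, 14] and minimum probability flow [5] find suitable couplings whenever they exist. These guarantees do not say at which loads they exist. Our algorithm is the symmetric perceptron rule, written in Daydreaming form and supplied with a normalization. The update is therefore classical, and our contribution is its capacity. The use of stability margins to obtain error correction goes back to [7, 15].

#### 1.1.3 Capacity calculations and methods

Gardner, Gutfreund and Yekutieli [13] computed the effect of symmetry by the replica method, for strongly diluted networks. Theumann [16] studied the connected network within an approximation.

Our proof uses graph matrices [17] and the asymptotically Gaussian behavior of sums over connected graphs [18, 19]. The closest works in method are those of Potechin and Xu on the Lovász theta function [20] and of de la Cerda et al. on ellipsoid fitting [21]. They construct witnesses from graph matrices by repeated correction, and our maps $T^\pm$ are analogues of the correction in [21]. Their witnesses must be positive semidefinite, whereas ours must have the right sign in every entry. Removing the last violated constraints in rapidly shrinking rounds is in the spirit of [22].

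## 2 Model, Algorithm, and Data

### 2.1 Hopfield networks

Let $X$ be the $N\times P$ matrix with columns $\xi^\mu$, and let $\circ$ denote the entrywise product. The *stabilities* of $J$ are

$$\Delta_{i\mu}(J)=\xi_i^\mu\sum_jJ_{ij}\xi_j^\mu=(X\circ JX)_{i\mu}.$$

The examples are *stored* if all stabilities are positive. We call $J$ *admissible* if it is symmetric with zero diagonal, every row has Euclidean norm at most $1$, and $|J_{ij}|\le J_{\max}$.

### 2.2 Short-dream algorithm

We keep the update of [4] and change how the dream $\sigma$ is produced. It starts at an example and flips one spin if that spin is insufficiently stable.

> **Algorithm 1.** Start from $J=0$. In each epoch, do the following for every pair $(i,\mu)$.
>
> 1. Set $\sigma=\xi^\mu$. If $\Delta_{i\mu}(J)\le1/\tau$, flip $\sigma_i$.
> 2. Set $J_{jk}\leftarrow J_{jk}+\dfrac{\xi_j^\mu\xi_k^\mu-\sigma_j\sigma_k}{\tau N}$ for all $j,k$.
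> 3. Clip each coupling to $[-J_{\max},J_{\max}]$.
> 4. For each $k$ in turn, if row $k$ has norm above $1$, divide row $k$ and column $k$ by that norm.

Each operation uses only information available at one synapse or one neuron.

### 2.3 Datasets

Proposition 1 holds for arbitrary examples, correlated or not. Everywhere else the entries of $X$ are independent uniform signs, $P=\lfloor\alpha N\rfloor$ with $\alpha$ fixed, and $J_{\max}=N^{-1/3}$. We write *whp* for "with probability tending to one as $N\to\infty$".

## 3 Results on synthetic data

### 3.1 Convergence

**Proposition 1.** *Suppose an admissible $J^*$ has all stabilities at least $\kappa>0$, and let $\tau\ge4/\kappa$. Then Algorithm 1 makes at most $\tau N^2/(4\kappa)$ nonzero updates. After at most that many epochs, $J$ never changes again, is admissible, and has all stabilities above $1/\tau$.*

*Proof.* This is the usual perceptron argument, in the Euclidean coordinates $(J_{jk})_{j<k}$. Write $\Delta_{i\mu}(J)=\langle a,J\rangle$, where $\|a\|^2=N-1$. A nonzero update adds $\eta a$ with $\eta=2/(\tau N)$. It changes $\|J-J^*\|^2$ by at most

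$$-2\eta(\kappa-1/\tau)+\eta^2N=-2\eta(\kappa-2/\tau)\le-\eta\kappa.$$

Steps 3 and 4 restore admissibility. They are projections onto convex sets containing $J^*$, so they do not increase the distance. Initially $\|J-J^*\|^2\le N/2$, which bounds the number of updates. An epoch without updates occurs only when all stabilities exceed $1/\tau$. ∎

With $J_{\max}=1$, any solution can be rescaled to be admissible. For large $\tau$ the algorithm then stores every dataset that symmetric zero-diagonal couplings can store.

### 3.2 Storage of uncorrelated data

For a standard Gaussian $\zeta$, put

$$\psi(b)=\mathbb E(\zeta+b)_+^2=(1+b^2)\Phi(b)+b\varphi(b).$$

The derivative of $\psi(b)/(1+2b^2)$ is $2(\varphi(b)-b\Phi(b))/(1+2b^2)^2$. Its numerator is positive for $b\le0$ and decreases strictly to $-\infty$ for $b\ge0$. It has a unique zero $b_*\approx0.506$, and we set

$$\beta=\max_b\frac{\psi(b)}{1+2b^2}=\Phi(b_*),\qquad\alpha_c=\frac1{2(1-\beta)}.\tag{2}$$

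**Theorem 2.**

*(a) If $\alpha<\alpha_c$, there is $\kappa(\alpha)>0$ such that whp some admissible $J$ has $\Delta_{i\mu}(J)\ge\kappa(\alpha)$ for all $i,\mu$.*

*(b) If $\alpha>\alpha_c$, then whp the following holds. For every symmetric zero-diagonal $J$ and every $\theta\in\mathbb R^N$, not both zero, there are $i,\mu$ with $\xi_i^\mu\big((J\xi^\mu)_i-\theta_i\big)<0$.*

Networks of $0/1$ neurons with thresholds are equivalent to these by an affine change of variables. The theorem therefore determines the capacity defined in [5].

### 3.3 Retrieval of uncorrelated data

**Corollary 3.** *Fix $\alpha<\alpha_c$ and $\tau\ge4/\kappa(\alpha)$. Whp, Algorithm 1 stores all examples after $O(N^2)$ nonzero updates, and its output has the following properties. Take any example and flip its bits independently with probability $\delta\le1/4$.*

*(i) After one parallel step of (1), each neuron is wrong with probability at most*

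$$\exp\Big(-\frac1{32\tau^2\delta+3\tau N^{-1/3}}\Big).\tag{3}$$

*(ii) If $\delta\le1/(100\tau^2\log N)$, one parallel step recovers the example exactly with probability at least $1-N^{-2}$. So does one asynchronous sweep in random order.*

*Proof.* Storage follows from Theorem 2(a) and Proposition 1. If $n_j$ indicates a flipped bit, the aligned field on neuron $i$ is

$$(1-2\delta)\Delta_{i\mu}-2\sum_j\xi_i^\mu J_{ij}\xi_j^\mu(n_j-\delta).$$

An error requires the sum to reach $1/(4\tau)$. Its variance is at most $\delta$ and its terms are bounded by $N^{-1/3}$, so Bernstein's inequality gives (3). In case (ii), this bound is at most $N^{-3}$ for large $N$, and we sum over $i$.

For the asynchronous sweep, give the neurons independent uniform update times $u_i\in[0,1]$. The first neuron to be updated wrongly sees only the initial errors with later times. For each $i$, given $u_i$, such errors occur independently with probability $\delta(1-u_i)$. The same union bound applies. ∎

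In terms of the initial overlap $m_{\rm I}=1-2\delta$, the mean overlap after one step is asymptotically at least $1-2e^{-1/(16\tau^2(1-m_{\rm I}))}$. The one-step retrieval map is thus flat to all orders at $m_{\rm I}=1$, at every load below $\alpha_c$.

## 4 Derivation of the critical load

To store the examples we need a matrix $JX$ with the signs of $X$. To exclude storage we need a matrix with the signs of $X$ that is orthogonal to every $JX$. We construct both from polynomials in $X$, which reduces each problem to finding a positive function of Gaussian variables.

Deleting examples preserves Theorem 2(a), so we assume $\alpha>1$. Constants are independent of $N$. Put

$$Z=X/\sqrt N,\qquad W=ZZ^T,\qquad W'=Z^TZ,\qquad\ell=\log\log N.$$

We use four standard facts.

* **(F1)** A polynomial $f$ of degree $d$ in independent signs satisfies $\|f\|_p\le(p-1)^{d/2}\|f\|_2$ for $p\ge2$ [23].
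* **(F2)** Let $D_ef=(f(X)-f(X^e))/2$, where $X^e$ has entry $e$ flipped, and let $|\nabla f|^2=\sum_e(D_ef)^2$. Then $\|f-\mathbb Ef\|_p\le C\sqrt p\,\||\nabla f|\|_p$ for $p\ge2$ [24].
* **(F3)** There are $0<x_1<x_2$ such that the spectrum of $W$ lies in $[x_1,x_2]$ with probability at least $1-e^{-cN}$. The same holds with one column of $X$ removed [25].
* **(F4)** The expected spectral moments of $W$ converge to those of the Marchenko–Pastur law $\nu$. It is supported in $[x_1,x_2]$, with $\int x\,d\nu=\alpha$ and $\int x^{-1}d\nu=1/(\alpha-1)$. The law for $W'$ is $\nu'=\alpha^{-1}\nu+(1-\alpha^{-1})\delta_0$ [26].

If $O(N^2)$ variables have $L^{\log N}$ norm at most $A$, Markov's inequality shows that whp all are at most $e^3A$ in absolute value. We call this the *moment union bound*.

### 4.1 Graph expansions

A *shape* $G$ is a finite simple bipartite graph on neuron vertices and pattern vertices, with distinct left and right roots. Its other vertices are *interior*, and none of them is isolated. Isomorphisms preserve the types and each root. If $G$ has $n$ interior vertices, define

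$$M_G(a,b)=N^{-n/2}\sum_{\phi}\ \prod_{e\in G}X_{\phi(e)}.$$

Here $\phi$ labels neuron vertices by distinct elements of $[N]$ and pattern vertices by distinct elements of $[P]$, and gives the roots the labels $a,b$. When the roots have the same type, $M_G$ has zero diagonal, and statements about entries refer to off-diagonal ones.

Two labelings give the same monomial exactly when they differ by an isomorphism. Hence, for shapes with at most $d$ edges,

$$\mathbb E\,M_G(a,b)M_H(a,b)=\mathbf 1_{G=H}\,w(G)\big(1+O(d^2/N)\big),\qquad w(G)=|\mathrm{Aut}\,G|\,\alpha^{p(G)},\tag{4}$$

where $p(G)$ counts interior pattern vertices. The same calculation applies to graphs with one root. We also admit the path of length zero, denoted $\mathbf i$, with matrix $\sqrt N I$. The single edge $\mathbf e$ has matrix $X$.

An *expansion* is a finite formal sum $F=\sum c_GG$ with fixed root types, and its matrix is $[F]=\sum c_GM_G$. For two shapes, define $\langle G,H\rangle$ as the limit of the expected average entry of $M_G\circ M_H$, and extend bilinearly. By (4), shapes are orthogonal and $\|G\|^2=w(G)$.

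Expansions may depend on $N$. We call $F$ *tame* if its shapes have $\ell^{O(1)}$ edges and $\|F\|\le\exp(\ell^{O(1)})$.

A random matrix $E$ is *negligible* if it is equivariant under relabeling neurons and patterns, its entries are polynomials in $X$ of degree $\ell^{O(1)}$, and

$$\mathbb E\|E\|_F^2\le N\exp(\ell^{O(1)}).$$

We write $A\approx B$ if $A-B$ is negligible. By equivariance, (F1) and the moment union bound, whp all entries of a negligible matrix are at most $N^{-1/2+o(1)}$ in absolute value.

The *parallel composition* $G\parallel H$ identifies corresponding roots and keeps the interiors disjoint. We need three kinds of shapes.

* A *prime* has no edge between its roots, and its interior is nonempty, connected and adjacent to both roots.
* A *core* has a neuron left root and a pattern right root. It is a parallel composition of $k\ge2$ primes, with the edge between the roots added if $k$ is even.
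* A *chain* is either a path, or is obtained from a core or its transpose by attaching a path of length $\ge0$ at each root and moving the roots to the free ends.

Paths of length at least two are prime. So are cores and transposed cores with at least one attached edge.

**Lemma 4 (products).** *The following hold for shapes with $\ell^{O(1)}$ edges.*

*(a) If $G,H$ are parallel compositions of primes, then*

$$M_G\circ M_H\approx\sum_{\rm pairings}\Big(\prod_{\text{pairs }(\pi,\pi)}w(\pi)\Big)M_{\rm rest}.\tag{5}$$

*A pairing matches some primes of $G$ to isomorphic primes of $H$, and "rest" is the parallel composition of the unmatched primes.*

*(b) Let $G$ be a chain with right root $v$. Put $(Z_v,c_v)=(Z,1)$ if $v$ is a neuron and $(Z^T,\alpha)$ otherwise. Then*

$$M_GZ_v\approx M_{G^+}+c_vM_{G^-}.\tag{6}$$

*Here $G^\pm$ lengthens or shortens the right path by one edge, and $G^-$ is omitted if that path has length zero. The transposed rule holds on the left.*

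*Both rules extend to tame expansions, and (b) may be iterated $\ell^{O(1)}$ times.*

**Lemma 5 (tails).** *Let $g$ be a tame combination of primes with at most $d$ edges each. Whp all entries of $[g]$ are at most $C\sqrt{d\log N}\,\|g\|+o(1)$ in absolute value. If both roots are neurons, whp every row has squared norm $N(\|g\|^2+o(1))$.*

Both lemmas are proved in the Appendix.

We use (6) to define the multiplication of combinations of chains by $Z$ and $Z^T$. These operations are bounded, because $G\mapsto G^\pm$ is injective and changes $w$ by a bounded factor. The usual rules of associativity, transposition and adjointness hold for them: they hold for matrices, and pass to the limit for fixed shapes.

Rule (5) has a Gaussian interpretation. For each prime $\pi$ with neuron left root and pattern right root, take an independent centered Gaussian $\gamma_\pi$ of variance $w(\pi)$. Decompose

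$$\mathcal H=L^2(\gamma)=\mathbb R\oplus\mathcal G\oplus\mathcal C$$

into constants, linear functions, and the closed span of Wick (Hermite) monomials of degree at least two. Identify $1$ with $\mathbf e$, each $\gamma_\pi$ with $\pi$, and each higher Wick monomial with the core made of its primes.

This identification is isometric, since a prime repeated $k$ times contributes $k!\,w(\pi)^k$ to both squared norms. Equation (5) is the multiplication formula for Wick monomials [18]. Since $X\circ X$ is the all-ones matrix, tame polynomials satisfy

$$X\circ[hh']\approx[h]\circ[h'].\tag{7}$$

In particular, the matrix of a square has the signs of $X$, up to a negligible error.

### 4.2 Fields and certificates

We now build two families in $\mathcal H$. The superscript $+$ refers to fields of symmetric networks, and $-$ to certificates against storage.

**Paths.** By (F4), for polynomials $f,g$,

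$$\langle f(W)\mathbf e,g(W)\mathbf e\rangle=\alpha^{-1}\int xfg\,d\nu.$$

This defines $f(W)\mathbf e\in\mathcal H$ for every continuous $f$ on $[x_1,x_2]$. Set

$$\omega^+=\alpha\big(I-(\alpha-1)W^{-1}\big)\mathbf e,\qquad\omega^-=\alpha W^{-1}\mathbf e.$$

The moments in (F4) give $\langle\omega^\pm,\mathbf e\rangle=1$, $\|\omega^+\|^2=\alpha$ and $\|\omega^-\|^2=\alpha/(\alpha-1)$. Therefore

$$\omega^\pm=1+g^\pm,\qquad r_\pm:=\|g^\pm\|^2=(\alpha-1)^{\pm1},\tag{8}$$

where $g^\pm\in\mathcal G$ lies in the closed span of paths.

To approximate these elements, let $x_0=(x_1+x_2)/2$ and

$$f_N(x)=\frac{1-(1-x/x_0)^{\lceil\ell^2\rceil}}x.$$

This polynomial converges uniformly to $1/x$ on $[x_1,x_2]$. Define

$$J_N=\alpha\Big(I-\frac{f_N(W)}{\int f_N\,d\nu}\Big)\mathbf i,\qquad\omega_N^+=J_NZ,\qquad\omega_N^-=\alpha f_N(W)\mathbf e.$$

Then $\omega_N^\pm$ is tame and converges to $\omega^\pm$. The coefficient of $\mathbf i$ in $f(W)\mathbf i$ is $\int f\,d\nu$, so it vanishes in $J_N$. Thus $J_N$ is a symmetric combination of primes, of bounded norm.

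**Lemma 6.** *Whp all entries of $[\omega_N^-]-\alpha W^{-1}X$ are $o(1)$.*

This is also proved in the Appendix.

**Cores.** The next lemma measures the cost of symmetry.

**Lemma 7.** *For every $\varepsilon>0$ there are linear maps $T^\pm$, from combinations of cores to combinations of primes, that add $O(1)$ edges to each shape and have range orthogonal to all paths. They satisfy*

$$\|T^\pm Y\|^2=t_\pm\|Y\|^2,\qquad|t_\pm-(2\alpha-1)^{\pm1}|<\varepsilon,$$

$$Y+T^+Y=J_YZ,\qquad Y+T^-Y=ZB_Y.$$

*Here $J_Y$ is a symmetric combination of prime chains with $\|J_Y\|\le C\|Y\|$, and $B_Y$ is an antisymmetric combination of chains.*

*Proof.* Let $L$ and $R$ multiply on the left and right by $W$ or $W'$, as the dimensions require. Put $Y^\sharp=ZY^TZ$. Double integrals are with respect to $\nu(dx)\nu'(dy)$. For every polynomial $k(x,y)$ and combinations of cores $Y,Y'$, we claim that

$$\begin{aligned}\langle k(L,R)Y,Y'\rangle&=\langle Y,Y'\rangle\iint k,\\ \langle k(L,R)Y^\sharp,Y'\rangle&=0,\\ \langle k(L,R)Y^\sharp,Y'^\sharp\rangle&=\langle Y,Y'\rangle\iint xy\,k.\end{aligned}\tag{9}$$

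By (6), $W^aYW'^b$ is a combination of copies of $Y$ with attached paths. All of them are orthogonal to cores, except the copy with both lengths zero. The two lengths evolve separately, each by the same recursion as when $W^a$ or $W'^b$ multiplies a path of length zero. In that case the coefficient of length zero is the limiting normalized trace. The coefficient of $Y$ is therefore $\int x^ad\nu\int y^bd\nu'$, which proves the first identity.

In $W^aY^\sharp W'^b$ both attached paths have odd length, which proves the second. For the third, adjointness and transposition give

$$\langle W^aY^\sharp W'^b,Y'^\sharp\rangle=\langle W^{b+1}YW'^{a+1},Y'\rangle.$$

Now apply the first identity, together with $\int y^nd\nu'=\alpha^{-1}\int x^nd\nu$ for $n\ge1$.

Let $q$ be a polynomial approximating $z\mapsto1/z$ uniformly on $[x_1,2x_2]$. Consider

$$\begin{aligned}A^+Y&=\big\{q(L+R)(YZ^T+ZY^T)\big\}Z=q(L+R)(RY+Y^\sharp),\\ A^-Y&=Z\big\{q(L+R)(Z^TY-Y^TZ)\big\}=q(L+R)(LY-Y^\sharp).\end{aligned}$$

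The first expression in braces is symmetric and the second is antisymmetric. Their shapes have odd total attached length, so they are prime.

Write $q$ for $q(x+y)$ inside integrals. By (9), the core part of $A^+Y$ is $(\iint qy)Y$, and

$$\|A^+Y\|^2=\|Y\|^2\iint q^2(y^2+xy).$$

As the approximation improves, both integrals tend to

$$\delta_+=\iint\frac y{x+y}=\frac1\alpha\int\!\!\int\frac y{x+y}\,\nu(dx)\nu(dy)=\frac1{2\alpha}.$$

For $A^-$ the corresponding integrals are $\iint qx$ and $\iint q^2(x^2+xy)$. Both tend to $\delta_-=1-1/(2\alpha)$.

Divide $A^\pm Y$ by its core coefficient and call the result $Y+T^\pm Y$. Then $t_\pm$ tends to $1/\delta_\pm-1=(2\alpha-1)^{\pm1}$, and we fix a sufficiently accurate $q$. Every shape in $T^\pm Y$ is a prime containing a cycle, so it is not a path. ∎

### 4.3 Positive elements

The value of $\alpha_c$ comes from the following Gaussian inequality.

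**Lemma 8.** *Let $(r,t)$ be sufficiently close to $(\alpha-1,\,2\alpha-1)$ if $\alpha<\alpha_c$, or to $\big((\alpha-1)^{-1},(2\alpha-1)^{-1}\big)$ if $\alpha>\alpha_c$. Let $\lambda\in\mathcal H$ be nonnegative with norm $1$ and mean $m$, and let $a$ be the norm of its component in $\mathcal G$. Then*

$$a^2<\frac{m^2}r+\frac{1-m^2-a^2}t.\tag{10}$$

*Proof.* Write the linear component as $a\zeta$, with $\zeta$ standard Gaussian. Since $\lambda\ge0$, Cauchy–Schwarz gives

$$a+bm=\mathbb E\,\lambda(\zeta+b)\le\sqrt{\psi(b)}\qquad(b\in\mathbb R).\tag{11}$$

The pairs $(m,a)\in[0,1]^2$ satisfying (11) form a compact set. It suffices to prove (10) on that set at the two stated values of $(r,t)$.

At the first value, failure of (10) means

$$2\alpha a^2\ge1+\frac{\alpha m^2}{\alpha-1}.$$

Equation (11) at $-b_*$, followed by Cauchy–Schwarz, gives

$$a^2\le\Big(\psi(-b_*)+\frac{\alpha-1}\alpha b_*^2\Big)\Big(1+\frac{\alpha m^2}{\alpha-1}\Big).$$

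Hence $1\le2\alpha\psi(-b_*)+2(\alpha-1)b_*^2$. Since $\psi(b)+\psi(-b)=1+b^2$, we have $\psi(-b_*)=1+b_*^2-\beta(1+2b_*^2)$. Substituting gives

$$1+2b_*^2\le2\alpha(1-\beta)(1+2b_*^2),$$

that is, $\alpha\ge\alpha_c$.

At the second value, failure of (10) means

$$a^2+\frac{m^2}2\ge1-\frac1{2\alpha}.$$

If $a>0$, take $b=m/(2a)$ in (11) and use $\psi(b)\le\beta(1+2b^2)$. This gives $a^2+m^2/2\le\beta$. The same bound holds if $a=0$, because $\beta\ge1/2$. Thus $1-1/(2\alpha)\le\beta$, that is, $\alpha\le\alpha_c$. ∎

From now on take the sign $+$ if $\alpha<\alpha_c$ and $-$ if $\alpha>\alpha_c$, and drop it from the notation. Choose $\varepsilon$ in Lemma 7 so small that Lemma 8 applies.

**Proposition 9.** *There are a constant $c$ and tame $Y_N\in\mathcal C$ of bounded norm such that $h_N=c\omega_N+Y_N+TY_N$ satisfies, whp,*

$$X_{i\mu}[h_N]_{i\mu}\ge\tfrac14\qquad\text{for all }i,\mu.$$

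*Proof. Step 1: approximate positivity.* Let $\mathcal S$ be the space of all $c\omega+Y+TY$, with $c$ real and $Y\in\mathcal C$ a polynomial. We claim that the convex cone $\{h-p:h\in\mathcal S,\ p\ge0\}$ is dense in $\mathcal H$.

Otherwise, the separation theorem gives a nonnegative unit vector $\lambda\perp\mathcal S$. Write $\lambda=m+g+Y$ in the decomposition of $\mathcal H$. Orthogonality means

$$\langle g,\omega-1\rangle=-m,\qquad T^*g=-Y.$$

The map $T/\sqrt t$ is an isometry whose range is orthogonal to $\omega-1$. By Bessel's inequality and (8), $\|g\|^2\ge m^2/r+\|Y\|^2/t$. This contradicts Lemma 8.

Every nonnegative $p\in\mathcal H$ is a limit of squares of polynomials, because polynomials approximate $\sqrt p$ in $L^4(\gamma)$. So for any fixed $\eta>0$ there are $c$ and polynomials $Y_0\in\mathcal C$ and $Q_0$, all independent of $N$, with

$$\|c\omega+Y_0+TY_0-1-Q_0^2\|<\eta.$$

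For large $N$ this remains true with $\omega_N$ in place of $\omega$. Decompose that remainder as $m'+g'+Y'$, and subtract $Y'+TY'$. We obtain the tame polynomial

$$h^{(1)}=c\omega_N+(Y_0-Y')+T(Y_0-Y')=c_1+Q_0^2+g_1.$$

Here $c_1\ge1-\eta$, and $g_1=g'-TY'\in\mathcal G$ has norm at most $(1+\sqrt t)\eta$.

*Step 2: shrinking the Gaussian remainder.* Suppose

$$h^{(j)}=c_j+\sum_{k<j}Q_k^2+g_j,\qquad g_j\in\mathcal G,\qquad v_j=\|g_j\|^2.\tag{12}$$

Stop if $v_j\le(\log N)^{-2}$. Otherwise put

$$s=v_j^{1/4},\qquad U_j=\frac{g_j^2-v_j}{4s}\in\mathcal C,\qquad h^{(j+1)}=h^{(j)}+U_j+TU_j.$$

Completing the square gives

$$g_j+U_j=\frac{(g_j+2s)^2}{4s}-s-\frac{v_j}{4s}.$$

Thus (12) holds at $j+1$, with $Q_j=(g_j+2s)/(2\sqrt s)$ and $g_{j+1}=TU_j$. Since $\operatorname{Var}(g_j^2)=2v_j^2$, for $v_j\le1$ we have

$$c_{j+1}\ge c_j-2v_j^{1/4},\qquad\|U_j\|^2=\tfrac18v_j^{3/2},\qquad v_{j+1}=\tfrac t8v_j^{3/2}.$$

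For a sufficiently small constant $\eta$, it follows that $v_{j+1}\le v_j^{4/3}$, that every $c_j$ is at least $1/2$, and that $\sum_j\|U_j\|\le1$.

The process stops after $O(\log\ell)$ rounds. Each round increases the largest number of edges from $d$ to at most $2d+O(1)$, so all polynomials involved are tame. Let $h_N$ be the last $h^{(j)}$.

*Step 3: returning to matrices.* By (7) and (12),

$$X\circ[h_N]\approx c_j\mathbf 1\mathbf 1^T+\sum_{k<j}[Q_k]\circ[Q_k]+X\circ[g_j].$$

The middle term is entrywise nonnegative. By Lemma 5, whp all entries of the last term are at most $(\ell^{O(1)}/\log N)^{1/2}+o(1)=o(1)$ in absolute value. Every entry on the left is therefore at least $1/2-o(1)$. ∎

### 4.4 Low load

*Proof of Theorem 2(a).* The expansion $F=cJ_N+J_{Y_N}$ is a tame symmetric combination of prime chains. It has bounded norm, and $FZ=h_N$. Its matrix $[F]$ is exactly symmetric with zero diagonal.

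By Lemma 4 and Proposition 9, whp every entry of $X\circ([F]Z)$ is at least $1/5$. By Lemma 5, whp the rows of $[F]/\sqrt N$ have norm at most a constant $K$, and its entries are at most $N^{-1/2+o(1)}$ in absolute value. Hence $J=[F]/(K\sqrt N)$ is admissible, and all its stabilities are at least $\kappa=1/(5K)$. ∎

### 4.5 High load

*Proof of Theorem 2(b).* Let $u\in\{\pm1\}^P$ be uniform and independent of the examples. Multiply column $\mu$ of $X$ by $u_\mu$, and call the result $X$ again. It is uniform and independent of $u$. The stabilities with thresholds are now the entries of $X\circ H$, where $H=JX-\theta u^T$.

Define

$$D=c\alpha W^{-1}X+Z[B_{Y_N}].$$

By Lemmas 4 and 6, whp $D$ differs from $[h_N]$ by $o(1)$ in every entry. Thus $X\circ D\ge1/5$ entrywise, and (F1) bounds the entries of $D$ by $N^{o(1)}$. Moreover,

$$DX^T=c\alpha NI+\sqrt N\,Z[B_{Y_N}]Z^T\tag{13}$$

is exactly the sum of a diagonal and an antisymmetric matrix.

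To handle thresholds, let $\Pi$ be the orthogonal projector onto $\ker X\subset\mathbb R^P$, and set

$$D'=D-\frac{(Du)(\Pi u)^T}{\|\Pi u\|^2}.$$

Then $D'X^T=DX^T$ and $D'u=0$. Condition on $X$, which whp has rank $N$. The variable $\|\Pi u\|^2$ has mean $P-N$ and variance at most $2(P-N)$. Hoeffding's inequality gives, whp, $\|\Pi u\|_\infty\le C\sqrt{\log N}$ and $\|Du\|_\infty\le N^{1/2+o(1)}$. So $D'-D$ is entrywise $o(1)$, and all entries of $X\circ D'$ are positive.

For every symmetric zero-diagonal $J$ and every $\theta$, equation (13) gives

$$\sum_{i,\mu}(X\circ D')_{i\mu}(X\circ H)_{i\mu}=\operatorname{tr}(JXD'^T)-\theta^TD'u=0.$$

If no stability is negative, all must vanish, so $JX=\theta u^T$. Multiplying by $\Pi u$ gives $\theta=0$. Then $J=0$, because $X$ has rank $N$. ∎

## 5 Conclusions, discussion, and perspectives

Symmetric Hopfield networks can store up to $\alpha_c\approx1.632$ random patterns per neuron, and a local rule that can be iterated indefinitely attains every smaller load. This value lies inside the interval suggested by the simulations in [5].

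### 5.1 The cost of symmetry

Symmetry enters through the number $1/(2\alpha)$ in Lemma 7, which is the ratio of $N^2/2$ couplings to $NP$ constraints. As a consistency check, replace it by the unconstrained ratio $1/\alpha$. Then $r=t=\alpha-1$, and (10) becomes $\alpha a^2<1$. The largest possible value of $a^2$ is $\psi(0)=1/2$, which returns the Cover–Gardner capacity $2$. Symmetry thus removes half of the parameters but only about 18% of the capacity.

### 5.2 The benchmark for correlated data

Storage above $\alpha=1$ does not by itself show that a rule exploits correlations, since uncorrelated examples can be stored there too. The appropriate reference load is $\alpha_c$. This does not affect the comparisons of basins at equal load made in [4].

### 5.3 Perspectives

Our retrieval guarantees are exact recovery from order $N/\log N$ random errors, and the one-step bound (3) for a fixed error fraction. We have not proved that the basins have radius proportional to $N$. We also make no claim that the original Daydreaming rule, whose dreams start at random, reaches $\alpha_c$. These two questions remain open, as does the exact capacity for random-features data.

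## A Appendix: Supplementary proofs

### A.1 Proof of Lemma 4

Let $d$ bound the number of edges. The number of shapes, their weights, and the number of ways to identify vertices of two shapes are all at most $(Cd)^{Cd}=\exp(\ell^{O(1)})$.

*(a)* Group pairs of labelings according to which interior vertices of $G$ and $H$ receive equal labels. Each group corresponds to a partial matching of vertices. Glue the matched vertices and delete doubled edges, using $X_e^2=1$.

Suppose $k$ pairs are glued and $j$ interior vertices become isolated. An unmatched vertex keeps all its edges, so $j\le k$. Summing over the labels of the isolated vertices leaves the matrix of the reduced shape, with coefficient at most $\alpha^jN^{(j-k)/2}$. By (4), terms with $j<k$ are negligible.

If $j=k$, every edge at a matched vertex is doubled. Every interior neighbor of a matched vertex is then matched too. The matching therefore identifies whole primes of $G$ isomorphically with primes of $H$. Each paired prime $\pi$ admits $|\mathrm{Aut}\,\pi|$ identifications, and its labels contribute $\alpha^{p(\pi)}(1+O(d^2/N))$. This proves (5).

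*(b)* The rule is exact for the path of length zero. Otherwise, multiplication makes $v$ interior and joins it to a new root $v'$. Labelings in which $v'$ has a fresh label give $M_{G^+}$. In the remaining labelings, $v'$ coincides with some vertex $z$ of $G$, and the edge $vz$ is added modulo two. The only interior vertex that can become isolated is $v$.

Suppose first that $v$ does not become isolated. If $z$ was interior, the term is $N^{-1/2}$ times the matrix of a shape. If $z$ is the left root, the term is a diagonal matrix whose entries have $L^2$ norm at most $(Cd)^{Cd}$. Both are negligible.

The vertex $v$ becomes isolated exactly when it is a leaf with neighbor $z$. Roots of cores have degree at least two, so this case arises exactly when the right path has positive length. There are $c_vN-O(d)$ labels for $v$, and the term is $(c_v+O(d/N))M_{G^-}$. This proves (6).

These error bounds are uniform over shapes, so they survive summation over a tame expansion. Finally, if the entries of $E$ have degree at most $d$, then Cauchy–Schwarz, (F1) and (F3) give

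$$\mathbb E\|EZ\|_F^2\le\big(\mathbb E\|Z\|_{\rm op}^4\big)^{1/2}\big(\mathbb E\|E\|_F^4\big)^{1/2}\le C3^d\,\mathbb E\|E\|_F^2.$$

The same holds for $Z^T$ and for multiplication on the left. Errors therefore remain negligible through $\ell^{O(1)}$ multiplications. ∎

### A.2 Proof of Lemma 5

Write $g=\sum c_\pi\pi$, and let $f$ be one entry of $[g]$. It has mean zero. The operator $\mathcal N=\sum_eD_e$ multiplies each multilinear monomial by its degree. From $D_e(f^2)=2fD_ef-2(D_ef)^2$ we obtain

$$|\nabla f|^2=f\,\mathcal Nf-\tfrac12\mathcal N(f^2).$$

By (5), entrywise,

$$M_\pi M_{\pi'}=M_{\pi\parallel\pi'}+\mathbf 1_{\pi=\pi'}w(\pi)+\text{a negligible error}.\tag{14}$$

Let $|\pi|$ be the number of edges of $\pi$. In $|\nabla f|^2$, the ordered pair $(\pi,\pi')$ contributes $M_{\pi\parallel\pi'}$ with coefficient $c_\pi c_{\pi'}(|\pi'|-|\pi|)/2$. These terms cancel on exchanging $\pi$ and $\pi'$. The operator $\mathcal N$ enlarges the errors by a factor of at most $2d$ in $L^2$. Hence

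$$|\nabla f|^2=\sum_\pi c_\pi^2|\pi|\,w(\pi)+\text{error}\le d\|g\|^2+\text{error}.$$

By (F1), the error has $L^{\log N}$ norm at most $N^{-1/2+o(1)}$. Now (F2) with $p=\log N$ and the moment union bound prove the first claim.

For the second claim, average (14) over the label of the right root. The constant terms sum to $\|g\|^2$, up to a factor $1-1/N$. The average of $M_{\pi\parallel\pi'}$ is $N^{-1/2}$ times the normalized sum of a one-rooted graph with no isolated interior vertex. By (4), (F1) and the moment union bound, the nonconstant terms contribute at most $N^{-1/2+o(1)}$ in every row, whp. ∎

### A.3 Proof of Lemma 6

Lemma 4 gives $[\omega_N^-]\approx\alpha f_N(W)X$. It remains to bound the entries of $f(W)X$, where $f(z)=(1-z/x_0)^{\lceil\ell^2\rceil}/z$.

Let $\Gamma$ be the circle with center $x_0$ and radius $x_0-x_1/2$. It encloses $[x_1,x_2]$ at positive distance and does not enclose $0$. On $\Gamma$ we have $|f|\le C\rho^{\ell^2}$, with $\rho=1-x_1/(2x_0)<1$.

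Put $W_\mu=W-\xi^\mu(\xi^\mu)^T/N$. By (F3), whp $W$ and all the $W_\mu$ have their spectra in $[x_1,x_2]$. The resolvent identity gives

$$(W-z)^{-1}\xi^\mu=\Big(1-\tfrac1N(\xi^\mu)^T(W-z)^{-1}\xi^\mu\Big)(W_\mu-z)^{-1}\xi^\mu,$$

and the scalar factor is bounded on $\Gamma$. By Cauchy's formula,

$$|(f(W)X)_{i\mu}|\le C\rho^{\ell^2}\oint_\Gamma\big|\big((W_\mu-z)^{-1}\xi^\mu\big)_i\big|\,|dz|.$$

Condition on any $W_\mu$ with spectrum in $[x_1,x_2]$. It is independent of $\xi^\mu$, so the Khintchine and Minkowski inequalities bound the $L^p$ norm of the integral by $C\sqrt p$. By the moment union bound, whp every entry is at most

$$C\rho^{\ell^2}\sqrt{\log N}=C\rho^{\ell^2}e^{\ell/2}=o(1).\qquad∎$$
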